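\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\defin}[1]{\emph{#1}}
\newcommand{\setZ}{\mathbb{Z}}
\newcommand{\setQ}{\mathbb{Q}}
\newcommand{\setC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
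\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SU}{\mathrm{SU}_C}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ch}{ch}

\title[The theta map]{Vector bundles on curves and the injectivity of the theta map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a smooth complex projective curve of genus $g\geq 3$.
The theta map sends a general bundle of rank $r\geq 2$ and trivial determinant on $C$
to a divisor in the Jacobian.
We prove Beauville's conjecture that this map has degree one onto its image
when $C$ is not hyperelliptic, and degree two when it is.
No condition is imposed on the curve or on the rank.

In genus at least four we show more: every very stable bundle is determined by its theta divisor,
up to the symmetry coming from a hyperelliptic involution.
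\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Moduli spaces of vector bundles on a curve carry a non-abelian version of the classical theta functions.
The spaces of these functions are well understood; the Verlinde formula, for instance, gives their dimensions.
Far less is known about the maps that they define.

Let $C$ be a smooth complex projective curve of genus $g$, and let $\SU(r)$ be the moduli space
of semistable bundles on $C$ with rank $r$ and trivial determinant. For a general $V\in\SU(r)$, the set
\[
\Theta_V=\{L\in \Pic^{g-1}(C) : H^0(V\otimes L)\neq 0\}
\]
is a divisor, linearly equivalent to $r$ times the Riemann theta divisor $\Theta_{\cO}$.
The resulting rational map
\[
\vartheta\colon \SU(r)\dashrightarrow |r\Theta_{\cO}|,\qquad V\mapsto\Theta_V,
\]
is the \defin{theta map}. It is the map given by the ample generator of $\Pic\SU(r)$, see \cite{BNR}.
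If $C$ is hyperelliptic with involution $\iota$, then $V$ and $V^\dagger:=\iota^*V^*$ have the same theta divisor.
Beauville \cite[\S 6]{BeauvilleSurvey} proposed that for $g\geq3$ and general $V$, this is the only coincidence.
He called it a speculation, and it has since been known as his conjecture.

\smallskip
\noindent
\textbf{Main result:}
The conjecture is true (Theorem~\ref{thm:main}).
For every curve of genus $g\geq 3$ and every $r\geq 2$, the theta map has degree one onto its image
if $C$ is not hyperelliptic, and degree two if $C$ is hyperelliptic.

\smallskip
\noindent
\textbf{Second result:}
For $g\geq4$, the word ``general'' can be made explicit. Let $V$ be very stable, that is,
without non-zero nilpotent Higgs fields. Then
\begin{itemize}
\item the only bundles of rank $r$ and degree zero with theta divisor $\Theta_V$ are $V$ and,
in the hyperelliptic case, $V^\dagger$;
\item the differential of $\vartheta$ at $V$ is injective, provided that $V\not\cong V^\dagger$ in the hyperelliptic case.
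\end{itemize}
These statements are Theorem~\ref{thm:verystable} and Proposition~\ref{prop:immersion}.

\medskip

In rank two the conjecture is known \cite{DesaleRamanan,Beauville88},
and $\vartheta$ is even an embedding for non-hyperelliptic curves \cite{BrivioVerra96,GeemenIzadi}.
We quote this case in genus three. Beauville \cite{BeauvilleGenus23} proved that $\vartheta$ is generically finite in genus two,
and finite when $g=r=3$.
For $r\geq 3$, Brivio and Verra \cite{BrivioVerra12} proved generic injectivity when $C$ is general and $g$ is very large compared with $r$.
Hitching and Hoff \cite{HitchingHoff} extended this to Petri general curves of genus above $(2r+2)(2r+1)$.
That is the best earlier result known to us. It leaves out the special curves, and all small genera.

\medskip

Two steps of the proof have analogues in Alexandersson's work on Gelfand--Tsetlin polytopes \cite{Alexandersson}.
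There, rows are inserted in a pattern in order to refine its weight.
In the finest case, where all steps have size one, a statement about lattices is proved along a flag of faces, one equation at a time.
Patterns are also sorted by a discrete invariant, the tiling of De Loera and McAllister \cite{LoeraMcAllister},
from which dimensions are computed.
Our proof runs as follows.

We embed $V$ in a very positive bundle and refine the inclusion into steps of length one.
Each step gives one ample equation, and this allows us to follow a lattice, the second cohomology group,
from a projective bundle down to a resolution of $\Theta_V$.
The class group of $\Theta_V$ is then so small that the Fourier--Mukai transform of $V$ can be recognized in it.
In genus three $\Theta_V$ is a surface, and a Noether--Lefschetz theorem is needed.
We prove it by moving the steps of the refinement, and sorting the singular points by type.

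Several ingredients are classical. The use of Picard bundles to study such loci is due to
Fulton and Lazarsfeld \cite{FultonLazarsfeld,Lazarsfeld}, and Lemma~\ref{lem:lefschetz} is an instance of
Sommese's Lefschetz theorem \cite{Sommese}; see also \cite{Debarre}.
Recovering a sheaf from its transform is due to Mukai \cite{Mukai}.
The analogous finiteness question for determinantal hypersurfaces in projective space is treated in \cite{ReichsteinVistoli}.

\section{Preliminaries}

We assume some familiarity with Jacobians and with Hodge theory, as presented in \cite{ACGH} and \cite{Voisin}.

\subsection{Notation}

From now on $g\geq 3$. We write $K$ for the canonical bundle of $C$, and $J=\Pic^{g-1}(C)$.
The class of the Riemann theta divisor is $\theta\in H^2(J,\setZ)$.
Since $g\geq3$, the hard Lefschetz theorem gives
\begin{equation}\label{eq:HL}
\theta\cdot x=0,\quad x\in H^2(J,\setQ)\quad\Longrightarrow\quad x=0.
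\end{equation}
Fix a Poincar\'e bundle $\cP$ on $C\times J$ that is trivial on $\{p_0\}\times J$ for some point $p_0$.
Its restriction $\cP_p$ to $\{p\}\times J$ lies in $\hat J=\Pic^0(J)$.
The projection $C\times J\to J$ is called $q$, and pullbacks from $C$ are not indicated.
Projective bundles parametrize lines, and $\End_0$ denotes the traceless endomorphisms.

\subsection{Theta divisors}

Let $V$ have rank $r$ and degree zero. The complex $Rq_*(V\otimes\cP)$ is represented by a map
$A\colon\cE_0\to\cE_1$ of vector bundles on $J$ of the same rank.
At $L\in J$, its kernel and cokernel are $H^0(V\otimes L)$ and $H^1(V\otimes L)$.
By Grothendieck--Riemann--Roch, $\ch\cE_1-\ch\cE_0=r\theta$; see \cite[Ch.~VIII]{ACGH}.

We say that $V$ \defin{has a theta divisor} if $\det A$ is not identically zero.
Then $\Theta_V$ is by definition the divisor of $\det A$, and we put
\[
\cF_V=\coker A,\qquad \cG_V=\coker A^{t}.
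\]
These are Cohen--Macaulay sheaves on $\Theta_V$. They do not depend on the choice of $A$, and as sheaves on $J$ they satisfy
\begin{equation}\label{eq:ch}
\ch\cF_V=\ch\cG_V=r\theta .
\end{equation}

\subsection{Very stable bundles}

We view $\phi\in H^0(V\otimes L)$ as a map $L^{-1}\to V$.
By Serre duality, we view $\psi\in H^1(V\otimes L)^*$ as a map $V\to L^{-1}\otimes K$.
The two compositions are a \defin{Higgs field} $\phi\psi\in H^0(\End V\otimes K)$ and its trace $\psi\phi\in H^0(K)$.

Deform $V$ by $\xi\in H^1(\End V)$ and $L$ by $v\in H^1(\cO_C)=T_LJ$.
The derivative $\dot A$, seen as a map from $\ker A$ to $\coker A$, is the cup product with $\xi+v$. Hence
\begin{equation}\label{eq:petri}
\langle\psi,\dot A\phi\rangle=\langle\xi,\phi\psi\rangle+\langle v,\psi\phi\rangle .
\end{equation}

A bundle is \defin{very stable} if it has no non-zero nilpotent Higgs field.
Laumon \cite{Laumon} proved that very stable bundles are stable, and that they form a dense open subset of the moduli space.
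The notion is invariant under twisting by line bundles, so the same holds in $\SU(r)$.
If $\psi\phi=0$, then $\phi\psi$ has square zero. Thus, for very stable $V$,
\begin{equation}\label{eq:nozerodiv}
\phi\neq0\text{ and }\psi\neq0\quad\Longrightarrow\quad\psi\phi\neq0 .
\end{equation}

\subsection{The Fourier--Mukai transform}

Choose an origin $L_0\in J$. Mukai \cite{Mukai} showed that the normalized Poincar\'e bundle on $\hat J\times J$
defines an equivalence $\cS\colon D^b(\hat J)\to D^b(J)$.
It turns translation by $N\in\hat J$ into tensor product with $N$.
The map $a\colon C\to\hat J$, $p\mapsto\cP_p$, is an Abel--Jacobi embedding.
The projection formula and relative duality give
\begin{equation}\label{eq:FM}
\cF_V[-1]=\cS\bigl(a_*(V\otimes L_0)\bigr),\qquad
\cG_V[-1]=\cS\bigl((-a)_*(V^*\otimes K\otimes L_0^{-1})\bigr).
\end{equation}

\begin{lemma}\label{lem:FM}
Let $V$ and $V'$ be bundles of rank $r$ and degree zero that have theta divisors, and let $N\in\Pic J$.
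\begin{enumerate}
\item If $\cF_{V'}\cong\cF_V\otimes N$, then $V'\cong V$.
\item If $\cF_{V'}\cong\cG_V\otimes N$, then $C$ is hyperelliptic and $V'\cong V^\dagger$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases \eqref{eq:ch} gives $\theta\cdot c_1(N)=0$, so $N\in\hat J$ by \eqref{eq:HL}.
We apply $\cS^{-1}$ and compare supports.

In the first case, $a(C)+N=a(C)$. Translation by $N$ then preserves the sum of $g-1$ copies of $a(C)$.
This sum defines a principal polarization, so $N=0$. Now \eqref{eq:FM} gives $V'\cong V$.

In the second case, $a(C)=N-a(C)$. There is thus an automorphism $\iota$ of $C$ with $a(p)+a(\iota p)=N$ for all $p$.
The divisors $p+\iota p$ are all linearly equivalent, so $C$ is hyperelliptic with involution $\iota$.
By \eqref{eq:FM}, we have $V'\otimes L_0\cong\iota^*(V^*\otimes K\otimes L_0^{-1})$.
Every $L\in J$ satisfies $L\otimes\iota^*L\cong K$, and therefore $V'\cong V^\dagger$.
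\end{proof}

\section{Refined presentations of a bundle}

The \defin{weight} of a chain of subsheaves of full rank in a bundle is the list of lengths of its successive quotients.
Inserting a sheaf in the chain refines the weight. We work with chains of weight $(1,\dots,1)$, of the following kind.

\begin{definition}[Standard presentation]
A \defin{standard presentation} of a bundle $V$ of degree zero is an exact sequence
\[
0\longrightarrow V\longrightarrow E\xrightarrow{(\ell_1,\dots,\ell_n)}\bigoplus_{j=1}^n\setC_{p_j}\longrightarrow0,
\]
where $E$ is an iterated extension of line bundles of degree at least $g$,
and $\ell_j$ is a linear form on the fibre $E_{p_j}$. The points $p_j$ need not be distinct.
\end{definition}

\begin{example}
Let $x_1,\dots,x_m$ be distinct points, with $m$ large, and put $E=V(x_1+\dots+x_m)$.
The chain $V\subset V(x_1)\subset V(x_1+x_2)\subset\dots\subset E$ has weight $(r,\dots,r)$.
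Choosing a basis of each $E_{x_i}^*$ refines it to a standard presentation.
Thus every $V$ has one. Writing $j$ in row $i$ whenever $p_j=x_i$ records the refinement
as a standard tableau whose shape is a disjoint union of rows.
\end{example}

Given a standard presentation, we may take
\[
\cE_0=q_*(E\otimes\cP),\qquad \cE_1=\bigoplus_{j=1}^n\cP_{p_j},
\]
both of rank $n$. The projective bundle $\PP=\PP(\cE_0)$ has dimension $g+n-1$.
Its points are the pairs $(L,[s])$ with $0\neq s\in H^0(E\otimes L)$.
The \defin{scheme of sections} $Y\subset\PP$ is defined by the $n$ equations
\begin{equation}\label{eq:equations}
\ell_j(s(p_j))=0,\qquad j=1,\dots,n .
\end{equation}
The fibre of the projection $\pi\colon Y\to J$ over $L$ is $\PP H^0(V\otimes L)$.

\begin{lemma}\label{lem:lefschetz}
We have $H_i(\PP,Y;\setZ)=0$ for $i\leq g-1$.
\end{lemma}
\begin{proof}
For a line bundle $M$ of degree at least $g$, the dual of the Picard bundle $q_*(M\otimes\cP)$ is ample,
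see \cite{FultonLazarsfeld} or \cite[Ch.~VII, \S2]{ACGH}.
The bundle $\cE_0^*$ is an iterated extension of such duals, so it is ample. In other words, $\cO_\PP(1)$ is ample.

The $j$th equation in \eqref{eq:equations} is a section of $\cO_\PP(1)\otimes\cP_{p_j}$, which is also ample.
Its non-vanishing locus $U_j$ is therefore affine.

Put $d=\dim\PP$. An affine open subset of $\PP$ has no integral cohomology above degree $d$, by the theorem of Andreotti and Frankel.
Intersections of affine open subsets are affine.
Adding one set at a time, the Mayer--Vietoris sequence shows that a union of $j$ affine open subsets
has no cohomology in degrees at least $d+j$. Hence
\[
H_i(\PP,Y;\setZ)\cong H^{2d-i}(U_1\cup\dots\cup U_n,\setZ)=0\qquad\text{for } i\leq d-n=g-1 . \qedhere
\]
\end{proof}

\subsection{The geometry of the theta divisor}

Consider the derivative of the equations \eqref{eq:equations} at a point $(L,[\phi])\in Y$.
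Along the fibres of $\PP\to J$, its image is that of $A$. The remaining directions are described by \eqref{eq:petri}.
Consequently, the cokernel of the derivative is dual to
\begin{equation}\label{eq:obstruction}
\{\psi\in H^1(V\otimes L)^* : \psi\phi=0\}.
\end{equation}
This description is valid in families, since it only involves $R^1q_*$, the cup product and Serre duality.

We put $Z=\{L\in J: h^0(V\otimes L)\geq2\}$.

\begin{proposition}\label{prop:geometry}
Let $V$ be very stable.
\begin{enumerate}
\item The scheme $Y$ is smooth and connected, of dimension $g-1$, and $V$ has a theta divisor $\Theta$.
\item The divisor $\Theta$ is irreducible and normal, and $\dim Z\leq g-3$.
The map $\pi$ is an isomorphism over $\Theta^\circ=\Theta\setminus Z$.
\item On $\Theta^\circ$ we have $\cG_V\cong\cO_\PP(1)$ and $\cF_V\otimes\cG_V\cong\cO_J(\Theta)$.
\item The canonical bundle of $Y$ is $\pi^*\cO_J(\Theta)$.
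\end{enumerate}
\end{proposition}
\begin{proof}
The space \eqref{eq:obstruction} vanishes by \eqref{eq:nozerodiv}, so $Y$ is smooth of dimension $g-1$.
It is non-empty and connected by Lemma~\ref{lem:lefschetz}.
Its image is the zero set of $\det A$, which is thus an irreducible hypersurface.

It follows that $\pi$ is generically finite. Hence $\pi^{-1}(Z)$ has dimension at most $g-2$, and $\dim Z\leq g-3$.
Near a point of $\Theta^\circ$ we can choose frames in which $A=\operatorname{diag}(1,\dots,1,t)$.
Both $Y$ and $\Theta$ are then the scheme $t=0$.
So $\Theta$ is a hypersurface that is smooth in codimension one, and it is normal.

On $\Theta^\circ$ there is an exact sequence of vector bundles
\[
0\to\cO_\PP(-1)\to\cE_0\to\cE_1\to\cF_V\to0 .
\]
Dualizing it and taking determinants gives (3).
Finally, $\omega_\PP=\cO_\PP(-n)\otimes\det\cE_0^*$, so adjunction gives $\omega_Y=\pi^*(\det\cE_1\otimes\det\cE_0^*)$.
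\end{proof}

\begin{corollary}\label{cor:picard}
Let $V$ be very stable. The restriction map $\Pic\PP\to\Pic Y$ is surjective in each of the following cases:
\begin{itemize}
\item $g\geq4$;
\item $g=3$, and $\NS(Y)_\setQ$ lies in the image of $H^2(\PP,\setQ)$.
\end{itemize}
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:lefschetz} and universal coefficients, the map $H^i(\PP,\setZ)\to H^i(Y,\setZ)$ is bijective for $i\leq g-2$,
and injective with torsion-free cokernel for $i=g-1$.
In particular $\Pic^0\PP\cong\Pic^0Y$.
In both cases, the Chern class of a line bundle on $Y$ comes from $H^2(\PP,\setZ)$.
Its preimage has type $(1,1)$, because restriction is an injective morphism of Hodge structures.
\end{proof}

The map $\pi$ may contract a divisor, but only in one way.

\begin{lemma}\label{lem:contracted}
Let $V$ be very stable, and let $D\subset Y$ be a prime divisor with $\pi(D)\subseteq Z$.
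Then a general fibre of $D\to\pi(D)$ is a line $\Lambda$ in a fibre of $\PP$, and $D\cdot\Lambda=-2$.
\end{lemma}
\begin{proof}
Let $L$ be a general point of $\pi(D)$ and put $h=h^0(V\otimes L)\geq2$.
Near $L$, the preimage of $\pi(D)$ is a $\PP^{h-1}$-bundle, and it must be an open part of $D$.
Hence $\dim\pi(D)=g-1-h$.

The rank of $A$ is constant along $\pi(D)$ near $L$.
By \eqref{eq:petri}, the tangent space of $\pi(D)$ is annihilated by all products $\psi\phi$.
Both $\phi$ and $\psi$ range over spaces of dimension $h$, and the product has no zero divisors by \eqref{eq:nozerodiv}.
By Hopf's lemma on bilinear maps, the products span a space of dimension at least $2h-1$.
Thus $g-1-h\leq g-2h+1$, and $h=2$.

The general fibre $\Lambda$ is therefore a line, and $K_D\cdot\Lambda=-2$.
Proposition~\ref{prop:geometry} gives $K_Y\cdot\Lambda=0$, and the claim follows by adjunction.
\end{proof}

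\begin{example}
The trivial line bundle is very stable. Here $Y$ is the symmetric product $C^{(g-1)}$, and $\pi$ is the Abel--Jacobi map.
If $C$ is hyperelliptic, the points of $C^{(g-1)}$ that contain a pair $p+\iota p$ form a divisor as in the lemma.
\end{example}

\section{Recovering a bundle from its theta divisor}

The next proposition is the core of the paper. It holds in every genus $g\geq3$.

\begin{proposition}\label{prop:recover}
Let $V$ be very stable of rank $r$ and degree zero.
Suppose that $\Pic\PP\to\Pic Y$ is surjective for some standard presentation of $V$.
Let $V'$ be any bundle of rank $r$ and degree zero whose theta divisor equals $\Theta_V$.
Then $V'\cong V$, or else $C$ is hyperelliptic and $V'\cong V^\dagger$.
\end{proposition}
\begin{proof}
Write $\Theta=\Theta_V$ and $\cF'=\cF_{V'}$. Since $\Theta$ is reduced, the Cohen--Macaulay sheaf $\cF'$ has rank one on $\Theta$.
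Since $\Theta$ is normal, $\cF'$ is reflexive, and it is determined by its class in $\Cl\Theta=\Pic\Theta^\circ$.
The same is true for $\cF_V$, for $\cG_V$, and for their twists by line bundles.

The group $\Pic\Theta^\circ$ is a quotient of $\Pic Y$. By hypothesis and Proposition~\ref{prop:geometry},
it is generated by $\cG_V$ and the line bundles on $J$. Hence
\begin{equation}\label{eq:class}
[\cF']=k[\cG_V]+[N]\qquad\text{in }\Cl\Theta
\end{equation}
for some $k\in\setZ$ and $N\in\Pic J$.

It suffices to arrange that $k=\pm1$. Indeed, if $k=1$, then $\cF'$ is a twist of $\cG_V$.
If $k=-1$, it is a twist of $\cF_V$, by Proposition~\ref{prop:geometry}(3). In both cases Lemma~\ref{lem:FM} applies.

\medskip
\textbf{Case 1: $\pi^{-1}(Z)$ contains no divisor.}
Then $\dim Z\leq g-4$, so $H^i(J,\setQ)\to H^i(J\setminus Z,\setQ)$ is injective for $i\leq7$.
Let $j$ be the inclusion of the smooth divisor $\Theta^\circ$ in $J\setminus Z$.
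For a line bundle $M$ on $\Theta^\circ$, put $\mu(M)=c_1(M)-\tfrac{r}{2}j^*\theta$.
Grothendieck--Riemann--Roch gives
\[
\ch(j_*M)=j_*\bigl(e^{\mu(M)}\bigr)\cdot\frac{\sinh(r\theta/2)}{r\theta/2}.
\]
If the left hand side is $r\theta$, then its terms in degrees four and six vanish, so
\begin{equation}\label{eq:mu}
j_*\mu(M)=0,\qquad j_*\bigl(\mu(M)^2\bigr)=-\frac{r^3\theta^3}{12}\neq0 .
\end{equation}
By \eqref{eq:ch}, this applies to $\mu=\mu(\cG_V)$ and to $\mu'=\mu(\cF')$.

Equation \eqref{eq:class} says that $\mu'=k\mu+j^*x$ for some $x\in H^2(J,\setQ)$.
Applying $j_*$ gives $r\theta\cdot x=0$, so $x=0$ by \eqref{eq:HL}.
The second equation in \eqref{eq:mu} now shows that $k^2=1$.

\medskip
\textbf{Case 2: $\pi^{-1}(Z)$ contains a prime divisor $D$.}
By hypothesis and Lemma~\ref{lem:contracted}, the line bundle $\cO_Y(D)$ is $\cO_\PP(-2)$ twisted by a line bundle from $J$.
It is trivial on $\Theta^\circ$, so $2[\cG_V]$ comes from $\Pic J$.
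We may therefore assume that $k\in\{0,1\}$.

Suppose that $k=0$, so that $\cF'\cong N|_\Theta$. With $x=c_1(N)-r\theta/2$, we get
\[
r\theta=\ch\cF'=2e^{x}\sinh(r\theta/2).
\]
In degree four this gives $x=0$, by \eqref{eq:HL}. In degree six it then gives $r^3\theta^3/24=0$, which is false. Hence $k=1$.
\end{proof}

Together with Corollary~\ref{cor:picard}, this proves the following.

\begin{theorem}\label{thm:verystable}
Let $g\geq4$, and let $V$ be a very stable bundle of rank $r$ and degree zero.
Then $V$ has a theta divisor, which is irreducible and normal.
If a bundle $V'$ of rank $r$ and degree zero has the same theta divisor,
then $V'\cong V$, or else $C$ is hyperelliptic and $V'\cong V^\dagger$.
\end{theorem}

The same argument works to first order.

\begin{proposition}\label{prop:immersion}
Let $g\geq4$ and let $V\in\SU(r)$ be very stable. If $C$ is hyperelliptic, assume that $V\not\cong V^\dagger$.
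Then the differential of $\vartheta$ at $V$ is injective.
\end{proposition}
\begin{proof}
Take $V'=V$ in the proof of Proposition~\ref{prop:recover}.
In Case 2, the sheaf $\cF_V$ would be a twist of $\cG_V$, which Lemma~\ref{lem:FM} rules out.
So we are in Case 1, and $Z$ has codimension at least three in the hypersurface $\Theta$.
This depth condition and Kodaira vanishing give
\[
H^1(\Theta^\circ,\cO)=H^1(\Theta,\cO)=H^1(J,\cO).
\]

Let $V_\xi$ be a deformation of $V$ over $\DD=\operatorname{Spec}\setC[\epsilon]/(\epsilon^2)$ with theta divisor $\Theta\times\DD$.
The corresponding deformation $\cF_\xi$ of $\cF_V$ is a sheaf on $\Theta\times\DD$, invertible on $\Theta^\circ\times\DD$.
On this open set it is therefore isomorphic to $\cF_V\otimes N_v$,
where $N_v$ is the deformation of $\cO_J$ given by some $v\in H^1(J,\cO)$.
Both sheaves have depth at least two along $Z$, so they are isomorphic everywhere.

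By \eqref{eq:FM}, applied over $\DD$, the sheaf $a_*(V_\xi\otimes L_0)$ is the infinitesimal translate of $a_*(V\otimes L_0)$ by $v$.
Comparing annihilators shows that $v$ is tangent to $a(C)$ at every point.
The Gauss map of $a(C)$ is the canonical map, which is not constant, so $v=0$. Hence $V_\xi$ is a trivial deformation.
\end{proof}

\section{Curves of genus three}

In this section $g=3$ and $r\geq3$, so that $Y$ is a surface.
Our goal is to verify the second condition in Corollary~\ref{cor:picard} for a dense set of bundles.
We do this by fixing $E$ and varying the linear forms of the presentation.

Let $m$ be large and put $n=rm$. Choose distinct points $p_1,\dots,p_n$ and a line bundle $M$ with $M^{r}\cong\cO(p_1+\dots+p_n)$.
Set
\[
E=M^{\oplus r},\qquad \Aff=\prod_{j=1}^nE_{p_j}^* .
\]
A point $b=(\ell_1,\dots,\ell_n)\in\Aff$ with all $\ell_j\neq0$ is a standard presentation of a bundle $V_b$ with trivial determinant.
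Let $X\subset\PP\times\Aff$ be defined by \eqref{eq:equations}, and let $f\colon X\to\Aff$ be the projection.
Its fibre $Y_b$ is the scheme of sections of $V_b$.

\begin{lemma}\label{lem:versal}
There is an open set $B\subset\Aff$, with complement of codimension at least two, such that for all $b\in B$
the forms $\ell_j$ are non-zero and the Kodaira--Spencer map $T_bB\to H^1(\End_0V_b)$ is surjective.
\end{lemma}
\begin{proof}
The condition $\ell_j=0$ has codimension $r$, so assume that all $\ell_j\neq0$.
Let $\mathcal{A}\subset\End E$ be the sheaf of endomorphisms that preserve $V_b$.
The Kodaira--Spencer map is the connecting map
\[
T_b\Aff\twoheadrightarrow H^0(\End E/\mathcal{A})\to H^1(\mathcal{A})
\]
followed by $H^1(\mathcal{A})\to H^1(\End V_b)$.
By Serre duality, a traceless Higgs field $\Phi$ on $V_b$ annihilates its image only if $\Phi$ is also regular on $E$.
This means that $\Phi\in\mathfrak{sl}_r\otimes H^0(K)$, and that $\Phi(p_j)$ preserves $\ker\ell_j$ for every $j$.

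Such a $\Phi\neq0$ vanishes at no more than four points. At the other $p_j$ it is not a scalar, so it imposes a non-trivial condition on $\ell_j$.
The points $b$ where surjectivity fails thus have codimension at least $n-4-3(r^2-1)$, which is large.
\end{proof}

In particular, $b\mapsto V_b$ is a dominant rational map to $\SU(r)$, and $V_b$ is very stable for general $b$.

\subsection{Singular points and their types}

Let $\cZ$ be the scheme of all $(b,L,[\phi],[\psi])$, where $b\in B$, the elements
$\phi\in H^0(V_b\otimes L)$ and $\psi\in H^1(V_b\otimes L)^*$ are non-zero, and $\psi\phi=0$.
It is projective over $B$.

For such a point, the Higgs field $\phi\psi$ is traceless and non-zero.
By Lemma~\ref{lem:versal}, it defines a non-zero covector at $b$.
It follows from \eqref{eq:petri} and \eqref{eq:obstruction} that $f^{-1}(B)$ is smooth of dimension $\dim B+2$.
It also follows that $\cZ$ is the scheme of points of $f^{-1}(B)$ together with a line of covectors on $B$ that annihilates the image of $df$.
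This line is spanned by $\phi\psi$.

\begin{definition}[Type]
The \defin{type} of a point of $\cZ$ is the pair $(d,e)$, where $d$ and $e$ are the degrees of the zero divisors of $\phi$ and $\psi$.
\end{definition}

\begin{lemma}\label{lem:types}
The points of type $(d,e)$ form a set of dimension at most
\[
\dim B-1-(r-2)(d+e).
\]
The points of type $(0,0)$ form a smooth open subscheme of $\cZ$.
\end{lemma}
\begin{proof}
Let $\cM$ be the stack of bundles $W$ of rank $r$ and degree $r(g-1)$. It is smooth of dimension $-\chi(W,W)$.
The map $B\times J\to\cM$ given by $W=V_b\otimes L$ is smooth, by Lemma~\ref{lem:versal}.
Let $\cT_{d,e}$ be the stack of triples
\[
\cO\xrightarrow{\ \phi\ }W\xrightarrow{\ \psi\ }K,\qquad\psi\phi=0,
\]
in which $\phi$ and $\psi$ have zero divisors $D_1$ and $D_2$ of degrees $d$ and $e$.

Such a triple amounts to the two divisors, a bundle $F$ of rank $r-2$, and an iterated extension $W$
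with successive quotients $F_1=\cO(D_1)$, $F$ and $F_2=K(-D_2)$, starting with the subbundle.
The stack of extensions of a bundle $G'$ by a bundle $G$ has dimension $-\chi(G',G)$. Therefore
\[
\dim\cT_{d,e}=d+e-\chi(F,F)-\chi(F,F_1)-\chi(F_2,F)-\chi(F_2,F_1)
\]
whenever $\cT_{d,e}$ is non-empty. Expanding $\chi(W,W)$ and using Riemann--Roch, we get
\begin{align*}
\dim\cT_{d,e}-\dim\cM&=d+e+\chi(F_1,W)+\chi(W,F_2)-\chi(F_1,F_2)\\
&=d+e-rd-re-(g-1-d-e)\\
&=-(g-1)-(r-2)(d+e).
\end{align*}
The points of type $(d,e)$ are obtained by pulling $\cT_{d,e}$ back to $B\times J$ and dividing by the scalings of $\phi$ and $\psi$.
This adds $\dim B+g-2$ to the last expression, and gives the stated bound.

Type $(0,0)$ is an open condition. Also in families, a triple of this type is the same as an iterated extension of $K$, $F$ and $\cO$.
So $\cT_{0,0}$ is a tower of two vector bundle stacks over the stack of bundles $F$, and it is smooth.
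\end{proof}

Let $\Delta\subset B$ be the image of $\cZ$. The map $f$ is smooth over $B\setminus\Delta$.

\begin{lemma}\label{lem:node}
After removing from $B$ a closed subset of codimension at least two, the set $\Delta$ is a smooth divisor or empty, and the following holds.
For $b\in\Delta$, the surface $Y_b$ has exactly one singular point. In suitable local analytic coordinates near this point,
\[
f(u,y_1,y_2,y_3)=(u,\,y_1^2+y_2^2+y_3^2).
\]
\end{lemma}
\begin{proof}
Since $r\geq3$, Lemma~\ref{lem:types} allows us to remove the images of all types other than $(0,0)$.
Then $\cZ$ is smooth, of dimension at most $\dim B-1$.
By generic smoothness, we may further assume that $\Delta$ is a smooth divisor and that $\cZ\to\Delta$ is \'etale.

The fibres of $\cZ\to X$ are projective spaces. They are now finite, so $df$ has corank one at each critical point.
Near such a point we may write $f(u,y)=(u,h(u,y))$ with $y\in\setC^3$, and $\cZ$ is the scheme $\partial h/\partial y=0$.
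Since $\cZ\to B$ is unramified, the Hessian of $h$ with respect to $y$ is non-degenerate.
The Morse lemma with parameters gives the stated form.

At a critical point over $b$, the image of $df$ is $T_b\Delta$.
Hence all critical points over $b$ give the same Higgs field $\phi\psi$, up to a scalar.
As $\phi$ and $\psi$ have no zeros, the image of this Higgs field is $\phi(L^{-1})\otimes K$.
This determines the point $(L,[\phi])$.
\end{proof}

\subsection{Monodromy}

The fundamental group $\Gamma$ of $B\setminus\Delta$ acts on $H^2(Y_b,\setQ)$.

\begin{lemma}\label{lem:invariant}
Every $\Gamma$-invariant class in $H^2(Y_b,\setQ)$ is the restriction of a class on $\PP$.
\end{lemma}
\begin{proof}
Let $\PP'\subset\PP$ be the open set where $s(p_j)\neq0$ for all $j$. Its complement has codimension $r$.
The preimage $X'\subset X$ of $\PP'$ is a vector bundle over $\PP'$, of dimension $\dim\Aff+2$.

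We claim that $\dim(X\setminus X')\leq\dim\Aff$. Suppose that $s$ vanishes at exactly $k\geq1$ of the points $p_j$.
Then $s$ imposes $n-k$ independent conditions on $b$, and $s$ is an $r$-tuple of sections of a line bundle of degree $m+2-k\geq0$.
If this degree is at least five, the pairs $(L,[s])$ depend on $2+r(m-k)$ parameters.
They contribute dimension at most $\dim\Aff+2-(r-1)k$, which is at most $\dim\Aff$.
Otherwise they depend on at most $2+3r$ parameters, while $n-k\geq(r-1)m-2$ is larger than this. The claim follows.

The open set $X^+=X'\cup f^{-1}(B\setminus\Delta)$ is thus smooth and irreducible, and $X^+\setminus X'$ has codimension at least two.
Removing such a subset from a smooth variety does not change $H^2$, so
\[
H^2(X^+,\setQ)=H^2(X',\setQ)=H^2(\PP',\setQ)=H^2(\PP,\setQ).
\]
By Deligne's theorem on invariant cycles \cite[Th\'eor\`eme 4.1.1]{Deligne},
every invariant class comes from any smooth compactification of $f^{-1}(B\setminus\Delta)$.
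We choose one that contains $X^+$.
\end{proof}

\begin{proposition}\label{prop:NL}
For very general $b\in B$, the space $\NS(Y_b)_\setQ$ lies in the image of $H^2(\PP,\setQ)$.
\end{proposition}
\begin{proof}
For very general $b$, every class in $U=\NS(Y_b)_\setQ$ keeps type $(1,1)$ under parallel transport along any path in $B\setminus\Delta$;
see \cite[Ch.~5]{Voisin}. In particular, $U$ is preserved by $\Gamma$.
By Lemma~\ref{lem:invariant}, it is enough to show that $\Gamma$ acts trivially on $U$.
The space $B$ is simply connected, so $\Gamma$ is generated by the conjugates of small loops around $\Delta$.

Take a small disc transversal to $\Delta$, with coordinate $t$, and transport $U$ to a fibre $Y_t$ with $t\neq0$.
By Lemma~\ref{lem:node}, there is a single vanishing cycle $\delta$.
The Picard--Lefschetz formula says that the loop acts by
\[
\lambda\mapsto\lambda+(\lambda\cdot\delta)\delta .
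\]
If it acts non-trivially on $U$, then $\delta\in U$. All holomorphic two-forms on $Y_t$ then have zero integral over $\delta$.

We show that this is impossible. By adjunction, the relative canonical bundle over the disc is the pullback of $\det\cE_1\otimes\det\cE_0^*$.
This line bundle on $J$ has class $r\theta$ with $r\geq2$, so it is globally generated.
Choose a section whose pullback does not vanish at the singular point. It defines holomorphic two-forms $\omega_t$ on the fibres.
In the coordinates of Lemma~\ref{lem:node}, where $t=y_1^2+y_2^2+y_3^2$, we have
\[
\omega_t=w(y)\,\frac{dy_1\wedge dy_2\wedge dy_3}{dt},\qquad w(0)\neq0 .
\]
For $t>0$, the cycle $\delta$ is the real sphere of radius $\sqrt t$, and
\[
\int_\delta\omega_t=\pm2\pi w(0)\sqrt t+O(t).
\]
This is non-zero for small $t$.
\end{proof}

\section{The degree of the theta map}

We can now prove the main result.

\begin{theorem}\label{thm:main}
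Let $C$ be a smooth complex projective curve of genus $g\geq3$, and let $r\geq2$.
\begin{enumerate}
\item If $C$ is not hyperelliptic, then $\vartheta\colon\SU(r)\dashrightarrow|r\Theta_\cO|$ is birational onto its image.
\item If $C$ is hyperelliptic, then $\vartheta$ has degree two onto its image, and its general fibre is $\{V,V^\dagger\}$ with $V\not\cong V^\dagger$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $r=2$ this is proved in \cite{DesaleRamanan,Beauville88}, so assume that $r\geq3$.

The hypotheses of Proposition~\ref{prop:recover} hold for a Zariski dense set of bundles $V\in\SU(r)$.
For $g\geq4$ this is Corollary~\ref{cor:picard}.
For $g=3$ we combine that corollary with Proposition~\ref{prop:NL}, and recall that $b\mapsto V_b$ is dominant.
For these $V$, the fibre of $\vartheta$ through $V$ is $\{V\}$ in case (1), and it is contained in $\{V,V^\dagger\}$ in case (2).
This is a constructible condition, so it holds for general $V$. This proves (1).

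Now let $C$ be hyperelliptic. For $L\in J$ we have $\iota^*L\cong K\otimes L^{-1}$, and hence
\[
H^0(V^\dagger\otimes L)\cong H^0(V^*\otimes K\otimes L^{-1})\cong H^1(V\otimes L)^* .
\]
So $\Theta_{V^\dagger}$ and $\Theta_V$ have the same support and the same class.
For very stable $V$ the second divisor is prime, and the two are equal.

It remains to see that $V\mapsto V^\dagger$ is not the identity on $\SU(r)$.
By the rank two case, there is a stable $W\in\SU(2)$ with $W^\dagger\not\cong W$.
The point $W\oplus\cO^{\oplus(r-2)}$ is then not fixed.
\end{proof}

\section{Open questions}

We end with three questions that our method does not answer.

\begin{question}
Does Theorem~\ref{thm:verystable} hold in genus three?
The proof given here covers general bundles only, since the surface $Y$ may acquire extra divisor classes at special very stable bundles.
\end{question}

\begin{question}
Let $C$ be non-hyperelliptic. Is $\vartheta$ injective on the set of all stable bundles that have a theta divisor?
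Outside the very stable locus, the scheme $Y$ can be singular, and Lemma~\ref{lem:lefschetz} no longer controls the class group of $\Theta_V$.
\end{question}

\begin{question}
For bundles of non-integral slope, the theta divisor lives in a moduli space of bundles of higher rank instead of the Jacobian.
Is a general bundle still determined by its theta divisor, up to the evident symmetries?
\end{question}

\end{document}
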